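\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\PP{{\mathbb P}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}
\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}\def\cT{{\mathcal T}}
\def\an{{\rm an}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Lyubich measure]{Equidistribution and Entropy for the Lyubich Measure on a Berkovich Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baker and Rumely \cite{BR} attached to a rational function $f$ of degree $d\ge2$ over $\CC_v$ a probability measure $\mu$ on the Berkovich line with $f^*\mu=d\mu$ and $f_*\mu=\mu$, and named it after Lyubich. Over $\CC$, Lyubich's measure is also the limit of the preimages of each nonexceptional point, and it is the only invariant measure of entropy $\log d$. We prove nonarchimedean forms of these statements in every dimension, allowing points of indeterminacy.

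Let $f$ be a dominant rational self-map of a normal projective variety over a nonarchimedean field, whose topological degree $d$ exceeds its other dynamical degrees. After constructing $\mu$, we prove three theorems. If $f$ is separable, the preimages of a point (when they are defined) converge to $\mu$ exactly when the point lies outside an algebraic exceptional set; separability cannot be omitted. The entropy of $\mu$ is always $\log d-\int\log m_f\,d\mu$, where $m_f$ is the local degree. Finally, no invariant measure other than $\mu$ can have entropy $\log d$.

On the line, the entropy formula answers a question of Favre and Rivera-Letelier \cite{FR1}, who proved one inequality, as well as the equidistribution of preimages. In higher dimension, Chambert-Loir \cite{CL} constructed $\mu$ for polarized endomorphisms, Gignac \cite{Gi} proved equidistribution theorems for those with good reduction, and Favre, Truong and Xie \cite{FTX} bounded the topological entropy. The complex theory which serves as our model is in \cite{Ly,FLM,Ma,RS,BD,Gu,DS2,DNT}.
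\end{abstract}

\maketitle
\tableofcontents

\section{Backward orbits of points and curves.}

Let $K$ be an algebraically closed field of any characteristic, complete for a nontrivial nonarchimedean absolute value. Let $X\subset\PP^N$ be a normal projective variety over $K$ of dimension $k\ge1$, on which none of the coordinates $z_0,\dots,z_N$ vanishes identically. Let $f:X\dashrightarrow X$ be dominant, of degree $d=[K(X):f^*K(X)]$. In this section we define the operator which averages over the fibres of $f$, and we bound the degree of the preimage of a curve.

The Berkovich space $X^\an$ is compact Hausdorff, and all measures on it will be Radon measures. The letters $K',K''$ denote complete algebraically closed extensions of $K$. A point of $X(K')$ has an image in $X^\an$, and every point of $X^\an$ arises in this way. We call a point \emph{generic} if it lies over the generic point of the scheme $X$.

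\subsection{The hypothesis on degrees.}
Put $L={\mathcal O}_X(1)$. On a normal projective birational model of $X$ where $f,\dots,f^n$ are morphisms, let $L_j$ be the pullback of $L$ by $f^j$. Put
\[
e_n=(L_0\cdot L_n^{k-1}),\qquad \theta_n=e_n/d^n,\qquad \lambda=\lim_{n\to\infty}e_n^{1/n}.
\]
The limit exists; it is the $(k-1)$st dynamical degree of $f$ (\cite{DS1,Tr,Da}). \emph{We assume throughout that $\lambda<d$}, so that $\theta_n\to0$ exponentially. By log-concavity, this means that $d$ exceeds all the other dynamical degrees. The hypothesis holds when $k=1$ and $d\ge2$, and for polarized endomorphisms.

\subsection{Multiplicities.}
Let $V\subset X$ be the largest open set for which $f$ restricts to a finite morphism $U\to V$ on some open $U\subset X$. Let $q:V'\to V$ be the normalization of $V$ in a normal closure of $K(X)/f^*K(X)$. The embeddings of $K(X)$ in this normal closure, each repeated as often as the inseparable degree, give finite surjective maps $\sigma_1,\dots,\sigma_d:V'\to U$. For a geometric point $a$ of $V$, choose $a'$ above it and put
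\[
f^*[a]=\sum_{i=1}^d[\sigma_i(a')],\qquad P\varphi(a)=\frac1d\sum_{i=1}^d\varphi(\sigma_i(a')).
\]
As $V$ is normal, the automorphisms of $V'/V$ are transitive on geometric fibres. Hence the cycle $f^*[a]$ does not depend on $a'$, and its support is the whole fibre. Since $q$ is closed and surjective, both on schemes and on Berkovich spaces, $P$ preserves Zariski upper semicontinuity and Berkovich continuity.

For a measure $\nu$ carried by $V^\an$, define $\int\varphi\,d(f^*\nu)=d\int P\varphi\,d\nu$. The \emph{local degree} $m_f(y)$ at $y\in U^\an$ is the mass of $f^*\delta_{f(y)}$ at $y$. On the line it is the analytic multiplicity of \cite{BR}. It is upper semicontinuous, being the infimum of $d\,P\varphi(f(y))/\varphi(y)$ over positive continuous $\varphi$.

Put $V_1=V$ and $V_{n+1}=V\setminus f(U\setminus V_n)$. These are dense open sets. Their intersection $\Omega$ consists of the points all of whose backward orbits stay in $V$. It contains the generic point, and it is all of $X$ if $f$ is a finite morphism. Write $\Omega^\an=\bigcap V_n^\an$.

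The \emph{random backward orbit} of a point $y_0$ over $\Omega$ is obtained by choosing each $y_{j+1}$ uniformly from the $d$ terms of $f^*[y_j]$. Thus $P^n\varphi(y_0)$ is the expectation of $\varphi(y_n)$. This makes sense in $X(K')$, in $X^\an$ and in the scheme $X$, compatibly with the maps between them.

\subsection{Generic curves.}
A \emph{generic curve} is a nonconstant morphism $\gamma:\Gamma\to X_{K'}$, where $\Gamma$ is a smooth connected projective curve over some $K'$, which takes the generic point of $\Gamma$ to a generic point. Put $\deg\gamma=\deg\gamma^*L$.

\begin{lemma}\label{degree}
Let $\gamma$ be a generic curve and $n\ge1$. There are a finite cover $\tau:\Gamma'\to\Gamma$ and generic curves $\gamma_{ij}:\Gamma'\to X_{K'}$ such that $(\gamma_{i0},\dots,\gamma_{in})$, for $1\le i\le d^n$, are the backward orbits of $\gamma\circ\tau$, listed with multiplicity. For each $j$,
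\[
d^{-n}\sum_i\deg\gamma_{ij}\le\theta_j\deg(\gamma\circ\tau).
\]
\end{lemma}

\begin{proof}
Choose $K'(\Gamma')$ so that the finitely many backward orbits are rational over it. It suffices to prove the inequality for $j=n$.

Let $p_1,p_2:\tilde X\to X$ be the projections from the normalized graph of $f^n$. The effective divisor $D=p_{2*}p_1^*\dv(z_0)$ has degree $e_n$. Write the norm for $f^n$ of a general linear form as
\[
{\rm Nm}\Big(\sum_lT_l\,z_l/z_0\Big)=\sum_\beta c_\beta T^\beta,\qquad c_\beta\in K(X).
\]
For each $T\in K^{N+1}$ this lies in $H^0(X,{\mathcal O}(D))$, since the divisor of a norm is the pushforward of the divisor (\cite{Fu}, Proposition 1.4). Hence each $c_\beta$ lies there too. Let $\pi:X\to\PP^k$ be a finite linear projection. The hypersurface $\pi_*D$ is defined by a form $R$ of degree $e_n$, and $\pi^*\pi_*D\ge D$. As $X$ is normal, $c_\beta R\in H^0(X,L^{e_n})$.

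Evaluating at $\gamma\circ\tau$ gives
\[
\prod_i\Big(\sum_lT_l\,(z_l/z_0)\circ\gamma_{in}\Big)=\sum_\beta (c_\beta\circ\gamma\circ\tau)\,T^\beta .
\]
Compare the projective heights of the coefficient vectors over the function field $K'(\Gamma')$. By Gauss's lemma the left side has height $\sum_i\deg\gamma_{in}$. On the right, the coefficients are proportional to sections of $(\gamma\circ\tau)^*L^{e_n}$, so the height is at most $e_n\deg(\gamma\circ\tau)$.
\end{proof}

\section{The Dirichlet seminorm.}

We next introduce a seminorm which the powers of $P$ contract. It is an analogue, defined by restriction to curves, of the complex Sobolev norm of Dinh and Sibony \cite{DS2}. The estimate it provides takes the place of the area estimates for inverse branches in \cite{Ly,FLM,BD}.

\subsection{Energy on a curve.}
Let $\Gamma$ be as above, and let $\rho$ be the path metric on $\Gamma^\circ=\Gamma^\an\setminus\Gamma(K')$. A function $\psi$ on $\Gamma^\circ$ is \emph{piecewise affine} if it is obtained by composing the retraction onto a finite skeleton with a continuous piecewise affine function on that graph. Its energy is $\cE(\psi)=\int(\psi')^2$. We need three facts.

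\smallskip
(E1) If $\tau:\Gamma'\to\Gamma$ is finite, then $\psi$ is piecewise affine if and only if $\psi\circ\tau$ is, and in that case $\cE(\psi\circ\tau)=\deg(\tau)\,\cE(\psi)$.

(E2) $|\psi(c)-\psi(c')|^2\le\rho(c,c')\,\cE(\psi)$.

(E3) If $G:\RR^r\to\RR$ is piecewise affine and $|G(a)-G(b)|\le\sum w_i|a_i-b_i|$, then $\cE(G(\psi_1,\dots,\psi_r))^{1/2}\le\sum w_i\,\cE(\psi_i)^{1/2}$.
\smallskip

The first holds because $\tau$ induces a harmonic morphism of degree $\deg\tau$ between arbitrarily large skeleta, compatibly with the retractions (\cite{ABBR}; see also \cite{Th}, \S3.2). The other two follow from the inequalities of Cauchy--Schwarz and Minkowski.

\subsection{The space $\cD$.}
A generic curve maps $\Gamma^\circ$ to generic points of $X^\an$. We denote this map by $\gamma$ as well.

\begin{definition}
Let $\cD$ be the space of bounded continuous functions $\varphi$ on $O^\an$, for a dense Zariski open set $O$ depending on $\varphi$, such that $\varphi\circ\gamma$ is piecewise affine for every generic curve $\gamma$ and
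\[
\|\varphi\|_*^2:=\sup_\gamma\ \cE(\varphi\circ\gamma)/\deg\gamma<\infty.
\]
\end{definition}

From now on, a \emph{form} is a homogeneous polynomial $s$ with coefficients of absolute value at most $1$ which does not vanish identically on $X$. If $\deg s=m$ and $A>0$, put
\[
\|s\|=|s|/\max_l|z_l|^m,\qquad \beta_{s,A}=\min(-\log\|s\|,A).
\]
Then $-\beta_{s,A}$ is the minimum over $l$ of the functions $\log|s/z_l^m|$, each truncated to $[-A,0]$. On $\PP^1$ the truncation of $\log|T|$ has energy $A$. So (E1) and (E3) give
\begin{equation}\label{beta}
\|\beta_{s,A}\|_*\le(N+1)\sqrt{mA}.
\end{equation}
Let $\cT\subset\cD$ be the vector lattice generated by the constants and the $\beta_{s,A}$. It separates points, so it is dense in $C(X^\an)$.

We give $X(K')$ the spherical distance $\dist$. Since
\begin{equation}\label{lip}
\|s\|(y)\le\max(\|s\|(y'),\dist(y,y')),
\end{equation}
each $\varphi\in\cT$ satisfies $\varphi(y)=\varphi(y')$ whenever $\dist(y,y')$ is less than a positive constant depending only on $\varphi$.

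\begin{proposition}\label{contract}
If $\varphi\in\cD$, then $P^n\varphi\in\cD$ and $\|P^n\varphi\|_*\le\theta_n^{1/2}\|\varphi\|_*$.
\end{proposition}

\begin{proof}
Lemma \ref{degree} and the concavity of the square root give
\begin{equation}\label{branches}
d^{-n}\sum_i\cE(\varphi\circ\gamma_{ij})^{1/2}\le\|\varphi\|_*\big(\theta_j\deg(\gamma\circ\tau)\big)^{1/2}.
\end{equation}
Now apply (E3) and (E1) to $(P^n\varphi)\circ\gamma\circ\tau=d^{-n}\sum_i\varphi\circ\gamma_{in}$.
\end{proof}

\subsection{Evaluation at points.}
A generic point of $X^\an$ is \emph{divisorial} if it induces the Gauss norm on $K(t_1,\dots,t_k)$ for some transcendence basis $t_1,\dots,t_k$ of $K(X)$. Preimages of divisorial points are divisorial.

\begin{lemma}\label{two}
Let $x,x'$ be divisorial.

$A)$ If $a\in X(K')$ lies over $x$, the projection $X_{K'}^\an\to X^\an$ is constant near $a$.

$B)$ There is a constant $C$ such that $|\varphi(x)-\varphi(x')|\le C\|\varphi\|_*$ for all $\varphi\in\cD$.
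\end{lemma}

\begin{proof}
(A) On the neighborhood of $a$ where $|t_i-t_i(a)|<1$ for all $i$, every point induces the Gauss norm on $K[t_1,\dots,t_k]$. This norm has only finitely many extensions to $K(X)$, so the projection is locally constant there.

(B) Lift $x$ and $x'$ to $X(K')$. Join the lifts by an irreducible curve, and let $\gamma$ be its normalization, which is a generic curve. By (A), there are points of $\Gamma^\circ$ which map to $x$ and to $x'$. Apply (E2).
\end{proof}

Fix a divisorial point $\xi$ for the rest of the paper. In the next lemma it is essential that the coefficient of $\sqrt t$ does not depend on $a$.

\begin{lemma}\label{approx}
For each $a\in X(K')$ there is a constant $C_a$ with the following property. For every $t\ge1$ there are $K''\supset K'$ and a generic point $a'\in X(K'')$ such that $\dist(a,a')\le e^{-t}$ and
\[
|\varphi(a')-\varphi(\xi)|\le\big(\sqrt{t\deg X}+C_a\big)\|\varphi\|_*\qquad\text{for all }\varphi\in\cD.
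\]
\end{lemma}

\begin{proof}
Let $\pi:X\to\PP^k$ be a finite linear projection. Enlarge $K'$ so that there is a point $w\ne\pi(a)$ of $\PP^k(K')$ over the Gauss point. Let $\ell$ be the line through $w$ and $\pi(a)$, and let $\gamma$ be the normalization of a component of $\pi^{-1}(\ell)$ through $a$. By B\'ezout's theorem $\deg\gamma\le\deg X$. This curve maps onto $\ell$, so it passes through a lift of a divisorial point $x$. Thus it is generic, and by Lemma \ref{two}(A) some $c_0\in\Gamma^\circ$ maps to $x$.

Take a small disc in $\Gamma^\an$, with coordinate $T$, centered at a point over $a$. There is an $r>0$ such that $\gamma$ takes $\{|T|\le re^{-t}\}$ to within distance $e^{-t}$ of $a$, for all $t\ge0$. The boundary point $c_t$ of this disc satisfies $\rho(c_0,c_t)\le t+O_a(1)$. Let $a'$ be the image of a $K''$-point over $c_t$, and apply (E2) and Lemma \ref{two}(B).
\end{proof}

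\section{Construction of the Lyubich measure.}

The construction now takes only a few lines. For $k=1$ it gives the measure of \cite{BR}, and for a polarized endomorphism it gives that of \cite{CL}. Its complex counterparts are in \cite{RS,Gu,DS2}.

\begin{theorem}\label{exist}
There is a probability measure $\mu$ on $X^\an$ with the following properties.

$A)$ It gives no mass to proper subvarieties, and $f^*\mu=d\mu$, $f_*\mu=\mu$.

$B)$ For each divisorial $x$ there is a constant $C_x$ such that
\[
\Big|P^n\varphi(x)-\int\varphi\,d\mu\Big|\le C_x\theta_n^{1/2}\|\varphi\|_*\qquad\text{for all }\varphi\in\cD,\ n\ge0 .
\]

$C)$ There is a constant $C$ such that for all $\varphi\in\cD$ and $\psi\in L^\infty(\mu)$,
\[
\Big|\int\varphi\cdot(\psi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le C\theta_n^{1/2}\|\varphi\|_*\|\psi\|_\infty .
\]
\end{theorem}

\begin{proof}
The preimages of $\xi$ are divisorial, so $|P\varphi(\xi)-\varphi(\xi)|\le C\|\varphi\|_*$ by Lemma \ref{two}. Apply this to $P^n\varphi$ and use Proposition \ref{contract}. Since $\sum\theta_n^{1/2}<\infty$, the limit $\Lambda(\varphi)=\lim P^n\varphi(\xi)$ exists for every $\varphi\in\cD$, and
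\begin{equation}\label{poincare}
|\Lambda(\varphi)-\varphi(\xi)|\le C\|\varphi\|_*,\qquad \Lambda(P\varphi)=\Lambda(\varphi).
\end{equation}
As $\cT$ is dense, the measures $d^{-n}(f^*)^n\delta_\xi$ converge weakly to a probability measure $\mu$. For any form $s$ and $A\ge1$, (\ref{beta}) and (\ref{poincare}) give
\begin{equation}\label{tail}
\int A^{-1}\beta_{s,A}\,d\mu\le C_sA^{-1/2}.
\end{equation}
Hence $\mu(\{s=0\})=0$. Each $\varphi\in\cD$ is therefore bounded and continuous off a closed null set, and so $\Lambda(\varphi)=\int\varphi\,d\mu$.

It follows that $\int P\varphi\,d\mu=\int\varphi\,d\mu$ on $\cT$, that is, $f^*\mu=d\mu$. By monotone approximation, this identity extends to bounded Baire functions and to bounded semicontinuous functions. Since $P(\varphi\cdot\psi\circ f)=\psi\,P\varphi$, we obtain $f_*\mu=\mu$.

For (B), apply (\ref{poincare}) and Lemma \ref{two} to $P^n\varphi$. For (C), apply (\ref{poincare}) to $|P^n\varphi-P^n\varphi(\xi)|$. Together with (B), this gives
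\begin{equation}\label{L1}
\int\Big|P^n\varphi-\int\varphi\,d\mu\Big|\,d\mu\le C\theta_n^{1/2}\|\varphi\|_*,
\end{equation}
which implies (C).
\end{proof}

\section{The exceptional set.}

In this section we find all the points of $\Omega^\an$ whose preimages converge to $\mu$. Over $\CC$ this was done by Dinh, Nguy\^en and Truong (\cite{DNT}, Theorem 1.2), and on the Berkovich line by Favre and Rivera-Letelier \cite{FR1}. For polarized endomorphisms the answer was conjectured by Gignac \cite{Gi}.

The complex proof constructs inverse branches of $f^n$ on a fixed ball. Wild ramification can make that impossible here. Instead we follow the branches on a ball of radius $\exp(-n^5)$, which Lemma \ref{approx} shows is large enough.

Call a closed set $Z\subset X$ \emph{totally invariant} if $Z\cap\Omega$ is dense in $Z$ and $f^{-1}(Z\cap\Omega)\subset Z$.

\begin{theorem}\label{equi}
Suppose $f$ is separable. There is a largest totally invariant closed set $E\ne X$, possibly empty, and for every $x\in\Omega^\an$,
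\[
d^{-n}(f^*)^n\delta_x\to\mu\quad\text{if and only if}\quad x\notin E^\an .
\]
Consequently $\mu$ is the only probability measure with $f^*\mu=d\mu$ which gives no mass to proper subvarieties.
\end{theorem}

The proof requires three preliminary results. Only the first uses separability directly.

\begin{lemma}\label{hensel}
There is a form $b$ with $\{b\ne0\}\subset V$ and the following property. If $w,w'\in X(K')$ and $\dist(w,w')<\|b\|(w)$, then one can write $f^*[w]=\sum[y_i]$ and $f^*[w']=\sum[y_i']$ with
\[
\dist(y_i,y_i')\le\dist(w,w')/\|b\|(w)\qquad\text{for }i=1,\dots,d.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ generate $K(X)$ over $f^*K(X)$. Let $\Phi$ be its minimal polynomial, and write $z_l/z_0=R_l(\zeta)$. We view the coefficients of $\Phi$ and the $R_l$ as functions on the target. Choose a form $b_0$ so that $W=\{b_0\ne0\}$ lies in $V$, and so that these coefficients and the reciprocal of the discriminant of $\Phi$ are regular on $W$. Then $f^{-1}(W)$ is the \'etale cover of $W$ defined by $\Phi$. The points over $w\in W$ have affine coordinates $R_l(w,\zeta_i)$, where the $\zeta_i$ are the roots of $\Phi(w,\cdot)$.

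Each of the regular functions just named is a homogeneous polynomial divided by a power of $b_0$. Put $\varepsilon=\dist(w,w')$ and $M=C\|b_0\|(w)^{-j}$, with $C$ and $j$ fixed and large. If $\varepsilon<1/M$, these functions are bounded by $M$ at $w$ and $w'$, and their values there differ by at most $M\varepsilon$. The $\zeta_i$ are then bounded by $M$. The bound on the discriminant shows that their mutual distances, and the derivatives of $\Phi(w,\cdot)$ at them, are bounded below by a fixed power of $1/M$.

If $\varepsilon$ is less than a suitable fixed power of $1/M$, Newton's method now gives distinct roots $\zeta_i'$ of $\Phi(w',\cdot)$ with $|\zeta_i-\zeta_i'|\le M^c\varepsilon$. The corresponding points of $X$ are within $M^{c'}\varepsilon$ of each other. Here $c$ and $c'$ are constants. Take $b$ to be a small multiple of a high power of $b_0$.
\end{proof}

\begin{proposition}\label{almost}
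For each $\varepsilon>0$ there is a closed set $Y_\varepsilon\ne X$ such that, for every $x\in\Omega^\an\setminus Y_\varepsilon^\an$ and every continuous $\varphi:X^\an\to[0,1]$,
\[
\limsup_{n\to\infty}\Big|P^n\varphi(x)-\int\varphi\,d\mu\Big|\le\varepsilon .
\]
\end{proposition}

\begin{proof}
We can assume $\varphi\in\cT$. Let $J\ge1$ be an integer, to be chosen in terms of $\varepsilon$. Let $Y_\varepsilon$ be the proper closed set of points having a backward orbit which meets $\{b=0\}$ in fewer than $J$ steps. Lift $x$ to $a\in X(K')$. For large $n$, put $t=n^5$ and take $a'$ from Lemma \ref{approx}. By that lemma and (\ref{poincare}), once $n$ is large in terms of $a$,
\begin{equation}\label{near}
\Big|\psi(a')-\int\psi\,d\mu\Big|\le2\sqrt{t\deg X}\,\|\psi\|_*\qquad\text{for all }\psi\in\cD .
\end{equation}
In particular $P^n\varphi(a')\to\int\varphi\,d\mu$, since $t\theta_n\to0$.

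Couple the random backward orbits $(y_j)$ of $a$ and $(y_j')$ of $a'$, using the matching of Lemma \ref{hensel} whenever it applies and independent choices otherwise. Put $\beta=-\log\|b\|\ge0$. By induction on $l$, using (\ref{lip}),
\begin{equation}\label{shadow}
\sum_{j<l}\beta(y_j')<t\quad\Longrightarrow\quad\dist(y_l,y_l')\le\exp\Big(-t+\sum_{j<l}\beta(y_j')\Big).
\end{equation}
Since $x\notin Y_\varepsilon^\an$, the sum $\sum_{j<J}\beta(y_j)$ is bounded by a constant $B$ independent of $n$. When $t>B$, the same induction gives $\beta(y_j')=\beta(y_j)$ for $j<J$.

For $J\le j<n$, put $A_j=t/(4j^2)$ and $\psi_j=A_j^{-1}\beta_{b,A_j}$. Apply (\ref{near}) to $P^j\psi_j$, and use Proposition \ref{contract}, (\ref{beta}) and (\ref{tail}). We find that
\[
{\rm Prob}\big(\beta(y_j')\ge A_j\big)\le P^j\psi_j(a')\le Cj\,\big(t^{-1/2}+\theta_j^{1/2}\big),
\]
where $C$ is independent of $a$, $J$, $j$ and $n$. Choose $J$ so that $C\sum_{j\ge J}j\theta_j^{1/2}\le\varepsilon$.

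Outside an event of probability $\varepsilon+Cn^{-1/2}$, we then have $\sum_{j<n}\beta(y_j')\le B+t/2$. By (\ref{shadow}), this gives $\dist(y_n,y_n')\le e^{B-t/2}$, so $\varphi(y_n)=\varphi(y_n')$ for large $n$. Hence $|P^n\varphi(a)-P^n\varphi(a')|\le\varepsilon+o(1)$.
\end{proof}

The last step takes place in the Zariski topology. Related Noetherian arguments are used in \cite{DNT} and \cite{Gi}.

\begin{lemma}\label{noether}
Let $Y\subset X$ be closed, and let $E_Y$ be the set of points of $\Omega$ all of whose backward orbits stay in $Y$. Then the closure of $E_Y$ is totally invariant. The random backward orbit of any point of $\Omega\setminus E_Y$ almost surely leaves $Y$.
\end{lemma}

\begin{proof}
Let $p(x)$ be the probability that the orbit stays in $Y$. It is the decreasing limit of the functions $p_0=1_Y$, $p_{n+1}=1_Y\cdot Pp_n$. So it is upper semicontinuous on $\Omega$, and $p=1_Y\cdot Pp$. Thus $E_Y=\{p=1\}$ is closed in $\Omega$, and $f^{-1}(E_Y)\subset E_Y$. This proves the first assertion.

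Since $\Omega$ is an intersection of open sets, the generic points of the components of $\overline{E_Y}$ belong to $E_Y$. We claim that $f$ permutes them. Suppose this is known for those of dimension greater than $e$, and let $x$ be one of dimension $e$. A preimage $y$ of $x$ lies in $E_Y$ and has dimension $e$. It cannot lie on a component of larger dimension, since $x=f(y)$ would then do so too. Hence $y$ is one of the generic points of dimension $e$. The fibres over these finitely many points are nonempty and disjoint, and the claim follows by descending induction.

The claim shows that $f^{-1}(\Omega\setminus E_Y)\subset\Omega\setminus E_Y$. This space is Noetherian, so if it is nonempty, $p$ attains a maximum $c$ on it. Suppose $c>0$. The equation $p=1_Y\cdot Pp$ shows that a point where the maximum is attained lies in $Y$, and that the maximum is attained at all its preimages. Such a point belongs to $E_Y$, which is a contradiction. So $c=0$.
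\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
Let $Z\ne X$ be totally invariant. If $x\in Z^\an\cap\Omega^\an$, all the measures $(f^*)^n\delta_x$ are carried by $Z^\an$, whereas $\mu(Z^\an)=0$. So the normalized measures do not converge to $\mu$. Moreover, testing Proposition \ref{almost} on a function equal to $1$ on $Z^\an$ with integral less than $1/2$ shows that $x\in Y_{1/2}^\an$. Hence $Z\cap\Omega\subset E_{Y_{1/2}}$, and $E=\overline{E_{Y_{1/2}}}$ is the largest totally invariant proper closed set.

Now let $x\in\Omega^\an\setminus E^\an$ and $\varepsilon>0$. Since $E_{Y_\varepsilon}\subset E$, Lemma \ref{noether} gives an $M$ such that the backward orbit of $x$ leaves $Y_\varepsilon$ within $M$ steps with probability at least $1-\varepsilon$. Apply Proposition \ref{almost} at each of the finitely many possible first exit points. For continuous $\varphi$ with values in $[0,1]$, we obtain $\limsup|P^n\varphi(x)-\int\varphi\,d\mu|\le2\varepsilon$. This proves the convergence.

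If $\nu$ is as in the last assertion, it is carried by $\Omega^\an\setminus E^\an$. By dominated convergence, $\int\varphi\,d\nu=\int P^n\varphi\,d\nu\to\int\varphi\,d\mu$.
\end{proof}

\begin{example}
Without separability, both convergence at generic points and uniqueness can fail. Let $K$ have characteristic $p$, take $0<|c|<1$, and define $f$ on $\PP^2$ by
\[
f(y,z)=(y^p,\ z^{p^2}+cy^p).
\]
Here $d=p^3$ and $\lambda=p^2$. The map is purely inseparable and fixes the Gauss point, so $\mu$ is the Dirac mass there.

The series $g(y)=\sum_{j\ge0}c^{p^{2j}}y^{p^j}$ satisfies $g(y^p)=g(y)^{p^2}+cy^p$. It is entire and is not a polynomial, so it is transcendental over $K(y)$. Define a generic point $x$ by letting $|G|_x$ be the Gauss norm of $G(y,g(y))$, for $G\in K[y,z]$. The functional equation gives $f(x)=x$, and hence $f^*\delta_x=d\,\delta_x$. But $\delta_x\ne\mu$, since $|z|_x=|c|<1$.
\end{example}

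\section{The entropy of the Lyubich measure.}

From here on $f$ may be inseparable. On the line, Favre and Rivera-Letelier proved that $h_\mu(f)\ge\log d-\int\log m_f\,d\mu$, and asked whether equality always holds (\cite{FR1}, Theorem D and Question 2). They obtained equality when $\mu$ is carried by classical points, and their classification in \cite{FR2} settles the tame case. The obstacle they point to is the construction of a generating partition in the presence of wild ramification. We avoid it by coupling backward orbits.

\begin{theorem}\label{entropy}
The entropy of $\mu$ is
\[
h_\mu(f)=\log d-\int\log m_f\,d\mu .
\]
If $K$ has a countable dense subfield, as $\CC_v$ does, then the natural extension of $(f,\mu)$ is isomorphic to a Bernoulli shift.
\end{theorem}

\subsection{A coupling estimate.}
Fix $\vec\varphi=(\varphi_1,\dots,\varphi_r)\in\cT^r$, and give $\RR^r$ the $\ell^1$ norm. Let $Q_x$ be the law of $(\vec\varphi(y_1),\dots,\vec\varphi(y_n))$ along the random backward orbit of $x\in V_n^\an$. Let $D_n(x)$ be the transport distance from $Q_x$ to $Q_\xi$ for the cost $\sum_{j=1}^n|a_j-b_j|$.

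\begin{proposition}\label{coupling}
The integrals $\int D_n\,d\mu$ are bounded independently of $n$.
\end{proposition}

\begin{proof}
The law $Q_x$ depends weakly continuously on $x$, so $D_n$ is bounded and continuous on $V_n^\an$. List the backward orbits of $x$ with multiplicity, and let $a_{ij}$ be the value of $\vec\varphi$ at the $j$th point of the $i$th orbit. Define $b_{ij}$ in the same way for $\xi$. Both laws are uniform on these lists, so
\[
D_n(x)=\min_\sigma\ d^{-n}\sum_{i,j}|a_{ij}-b_{\sigma(i)j}|,
\]
where $\sigma$ runs over the permutations of $\{1,\dots,d^n\}$. The right side is a piecewise affine function of the $a_{ij}$, with Lipschitz constant $d^{-n}$ in each coordinate. By (E3), (\ref{branches}) and (E1), we have $D_n\in\cD$ and
\[
\|D_n\|_*\le\sum_{l=1}^r\|\varphi_l\|_*\sum_{j=1}^\infty\theta_j^{1/2}.
\]
Since $D_n(\xi)=0$, the result follows from (\ref{poincare}).
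\end{proof}

\subsection{Proof of the entropy formula.}
Let $\nu$ be an invariant probability measure. A \emph{box partition} for $\nu$ is the pullback $\alpha$, by some $\vec\varphi\in\cT^r$, of a finite partition of $\RR^r$ into boxes whose boundaries are null for $\vec\varphi_*\nu$. Box partitions approximate every finite measurable partition, so they suffice for computing $h_\nu(f)$. Let $N_\eta$ be the set of points which $\vec\varphi$ takes to within $\eta$ of these boundaries. Then $\nu(N_\eta)\to0$ as $\eta\to0$.

Write $H$ for Shannon entropy, and put
\[
\omega(u)=-u\log u-(1-u)\log(1-u)+u\log\#\alpha .
\]
This function is concave, and $\omega(u)\to0$ as $u\to0$. Let $\bar d$ be the transport distance between laws on words of length $n$, for the normalized Hamming cost. By Fano's inequality, $|H(Q)-H(Q')|\le n\,\omega(\bar d(Q,Q'))$.

\begin{proof}[Proof of Theorem \ref{entropy}]
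Let $\alpha$ be a box partition for $\mu$. Let $Q_x^\alpha$ be the law of the word $(\alpha(y_1),\dots,\alpha(y_n))$ when $y_0=x$, and put $Q^\alpha=\int Q_x^\alpha\,d\mu(x)$. As $f^*\mu=d\mu$, the law $Q^\alpha$ is that of the $\alpha$-names of length $n$ under $\mu$, read backwards. Hence $H(Q^\alpha)/n\to h_\mu(f,\alpha)$.

If $\alpha(y)\ne\alpha(y')$, then either $y\in N_\eta$ or $|\vec\varphi(y)-\vec\varphi(y')|>\eta$. Therefore
\[
\bar d(Q_x^\alpha,Q_{x'}^\alpha)\le\frac1n\sum_{j=1}^nP^j1_{N_\eta}(x)+\frac{D_n(x)+D_n(x')}{n\eta}.
\]
Integrate this, use Proposition \ref{coupling}, and let $n\to\infty$ and then $\eta\to0$. By the convexity of $\bar d$ we obtain
\begin{equation}\label{vwb}
\int\bar d(Q_x^\alpha,Q^\alpha)\,d\mu(x)\to0 .
\end{equation}

Put $I(x)=H(d^{-1}f^*\delta_x)$. Then $I=P(\log(d/m_f))$, so
\[
\int I\,d\mu=\log d-\int\log m_f\,d\mu .
\]
The word $(\alpha(y_j))$ is a function of the orbit, so the chain rule for entropy gives $H(Q_x^\alpha)\le\sum_{j<n}P^jI(x)$. By (\ref{vwb}) and Fano's inequality,
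\[
H(Q^\alpha)\le\int H(Q_x^\alpha)\,d\mu(x)+o(n)\le n\int I\,d\mu+o(n).
\]
Thus $h_\mu(f)\le\int I\,d\mu$.

The opposite inequality is Rokhlin's. Conditioning on $f(y)$ gives
\[
h_\mu(f,\alpha)\ge\int H(\alpha;\,d^{-1}f^*\delta_x)\,d\mu(x).
\]
As the boxes shrink, the integrand increases to the entropy $I_{\vec\varphi}(x)$ of the measure $\vec\varphi_*(d^{-1}f^*\delta_x)$. This is lower semicontinuous in $x$, because the atoms have masses in $d^{-1}\ZZ$ and can only merge in a limit. The functions $I_{\vec\varphi}$ form a directed family with supremum $I$. As $\mu$ is a Radon measure, their integrals have supremum $\int I\,d\mu$. This proves the formula.

In the natural extension, the past $(\alpha(y_j))_{j\le0}$ is a function of $y_0$. So (\ref{vwb}) and convexity show that the process $(\alpha(y_j))_{j\in\ZZ}$ is very weak Bernoulli. If $K$ has a countable dense subfield, then $X^\an$ is metrizable, and some increasing sequence of box partitions generates the Borel sets modulo $\mu$. By Ornstein's theorems \cite{Or}, a very weak Bernoulli process is isomorphic to a Bernoulli shift, and so is a system generated by an increasing sequence of such factors.
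\end{proof}

The next consequence was known for $k=1$ (\cite{FR1}, Theorem E).

\begin{corollary}
The entropy $h_\mu(f)$ vanishes if and only if $\mu$ is a point mass.
\end{corollary}

\begin{proof}
If the entropy is $0$, then $m_f=d$ almost everywhere. So $P^n(\varphi^2)=(P^n\varphi)^2$ almost everywhere, for each $\varphi\in\cT$. Integrating and using (\ref{L1}) gives $\int\varphi^2\,d\mu=(\int\varphi\,d\mu)^2$. Thus every $\varphi\in\cT$ is constant on the support of $\mu$. The converse is clear.
\end{proof}

\begin{example}
Some hypothesis on the degrees is needed. A hyperbolic matrix in ${\rm SL}_2(\ZZ)$ acts on the square of a Tate curve, with $d=1$. Haar measure on the skeleton satisfies both functional equations and has positive entropy, although the right side of the formula is $0$.
\end{example}

\section{Measures of entropy $\log d$.}

We end with the property by which Lyubich and Ma\~n\'e characterized the measure over $\CC$ (\cite{Ly,Ma}; see \cite{BD,Gu} for higher dimension). The bound $\log d$ for the topological entropy is due to Favre, Truong and Xie \cite{FTX}, so our interest is in the case of equality. On the line, uniqueness is noted in \cite{FR2} under the assumption that $\mu$ is carried by classical points.

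\begin{theorem}\label{unique}
Let $\nu$ be an $f$-invariant probability measure on $X^\an$ which gives no mass to the indeterminacy locus. Then $h_\nu(f)\le\log d$. Equality holds if and only if $\nu=\mu$ and $m_f=1$ almost everywhere for $\mu$.
\end{theorem}

As in Gromov's argument and its adaptations \cite{DS1,FTX}, we count orbits by means of intersection numbers. We will also need to know that the orbits counted are iterated preimages of comparatively few points.

\begin{lemma}\label{span}
Fix $\vec\varphi\in\cT^r$ and $\eta>0$. There are finite sets $S_l$ of divisorial points, with $\#S_l\le Cl^ke_l$ for $l\ge1$, having the following properties. Put $T_n=\bigcup_{j<n}f^{-j}(S_{n-j})$.

$A)$ For each $x$ whose forward orbit is defined, there is a point $y\in T_n$ such that $|\vec\varphi(f^jx)-\vec\varphi(f^jy)|\le\eta$ for $0\le j<n$.

$B)$ Let $s$ be a form. For the points $x$ with $s(x)=0$, one can instead take $y$ in a set of at most $C_sn^ke_n$ divisorial points.

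In both cases $y$ can be chosen as a Borel function of $x$.
\end{lemma}

\begin{proof}
Given $x$, choose $i$ so that $|z_i|$ is maximal at $x$. Let $G(x)$ consist of the functions $z_l/z_i$, together with the following ones. For each form $s'$ occurring in $\vec\varphi$, and each $c$ in a fixed finite subset of $K^\times$, take whichever of $(s'/cz_i^{\deg s'})^{\pm1}$ has absolute value at most $1$ at $x$. All these functions are regular at $x$, and they lie in a finite set $G$ independent of $x$. If the numbers $|c|$ are spaced finely enough over a large enough range, then every generic $y$ with $|g(y)|\le1$ for all $g\in G(x)$ satisfies $|\vec\varphi(y)-\vec\varphi(x)|\le\eta$.

Let $u_1,\dots,u_M$ be the functions $g\circ f^j$ with $g\in G(f^jx)$ and $0\le j<n$. They generate $K(X)$. The inequalities $|u_i|\le1$ define a strictly affinoid domain in $({\rm Spec}\,K[u_1,\dots,u_M])^\an$. It contains the image of $x$, so it is nonempty and has dimension $k$. Its reduction has dimension $k$ and is finite over the algebra generated by the reductions of the $u_i$ (\cite{BGR}, \S6.3.5). Every generic point of the reduction lifts to a point of the domain (\cite{Be}, Proposition 2.4.4). Hence the domain contains a point $y$ at which $k$ of the $u_i$ have algebraically independent reductions. This point is divisorial and satisfies the inequalities in (A). It can be chosen to depend only on the sets $G(f^jx)$.

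Define $S_l$ to be the set of generic points at which some $k$ functions $g_i\circ f^{j_i}$ have algebraically independent reductions, where $g_i\in G$ and $0=j_1\le\dots\le j_k<l$. Taking $j$ to be the least time occurring among the $k$ functions found above, we see that $f^j(y)\in S_{n-j}$. Thus $y\in T_n$.

For a given choice of the $k$ functions, the number of such points is at most the degree of the map $X\dashrightarrow(\PP^1)^k$ which they define. This is at most $C\,(L_{j_1}\cdots L_{j_k})$. Siu's inequality (\cite{La}, Theorem 2.2.15) says that if $A$ and $B$ are nef and $A$ is big, then $cA-B$ is pseudoeffective for $c\ge k(A^{k-1}\cdot B)/(A^k)$. So $k\theta_{l-j}L_l-L_j$ is pseudoeffective for $0\le j\le l$. Replacing one factor at a time, and using $j_1=0$ and the boundedness of the $\theta_j$, we find that
\[
(L_{j_1}\cdots L_{j_k})\le C\theta_l\,(L_l^k)\le Ce_l .
\]
There are $O(l^k)$ choices of the functions, which gives the bound on $\#S_l$.

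For (B), choose $c\in K^\times$ with $|c|<\min_{T_n}\|s\|$, and adjoin $u_0=s/(cz_i^{\deg s})$ to the list, where $i$ is the index chosen for $x$. The resulting point $y$ satisfies $\|s\|(y)\le|c|$, so $y\notin T_n$. Hence $u_0$ must be one of the $k$ functions with independent reductions. It occurs at time $0$, so the count just made applies with $l=n$. The bound does not depend on $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let $A$ be a countable union of proper subvarieties for which $\nu(A^\an)$ is as large as possible. The preimage of $A$ lies in another such union, so $A^\an$ is invariant up to a null set. As entropy is affine, it suffices to consider two cases: either $\nu$ is carried by $A^\an$, or it gives no mass to any proper subvariety.

Let $\alpha$ be a box partition for $\nu$, defined by $\vec\varphi$. Let $y=y(x)$ be given by Lemma \ref{span}, with $\eta$ small, and regard it as a random variable. We have $\alpha(f^jx)=\alpha(f^jy)$ unless $f^jx\in N_\eta$. So Fano's inequality gives
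\begin{equation}\label{fano}
H_\nu\Big(\bigvee_{j<n}f^{-j}\alpha\Big)\le H_\nu(y)+n\,\omega(\nu(N_\eta)).
\end{equation}

\smallskip
\noindent\emph{Case 1: $\nu$ is carried by $A^\an$.} Given $\varepsilon>0$, choose a form $s$ with $\nu(\{s=0\})\ge1-\varepsilon$. Use part (B) of the lemma where $s=0$, and part (A) elsewhere. Since $\#T_n\le Cd^n$,
\[
H_\nu(y)\le\log2+\log(C_sn^ke_n)+\varepsilon\log(Cd^n).
\]
By (\ref{fano}), it follows that $h_\nu(f)\le\log\lambda<\log d$.

\smallskip
\noindent\emph{Case 2: $\nu$ gives no mass to proper subvarieties.} Fix $\kappa>0$ with $e^\kappa\lambda<d$. Suppose $\psi$ is continuous on $U^\an$, that $|\psi|\le\kappa/2$, and that
\begin{equation}\label{weight}
\sum_{y\in f^{-1}(x)}e^{\psi(y)}\le d\qquad\text{for every divisorial }x,
\end{equation}
where the sum is taken without multiplicity. We claim that
\begin{equation}\label{pressure}
h_\nu(f)+\int\psi\,d\nu\le\log d .
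\end{equation}
By approximating $\psi$ from below, we reduce to the case where $\psi\in\cT$ and $|\psi|\le\kappa$. Include $\psi$ among the components of $\vec\varphi$, and write $\psi_n=\sum_{j<n}\psi\circ f^j$. Iterating (\ref{weight}) gives
\[
\sum_{y\in T_n}e^{\psi_n(y)}\le\sum_{j<n}d^j\,e^{\kappa(n-j)}\,\#S_{n-j}\le Cd^n\sum_{l\ge1}l^ke^{\kappa l}\theta_l\le C'd^n .
\]
By Jensen's inequality,
\[
H_\nu(y)+\int\psi_n(y(x))\,d\nu(x)\le\log(C'd^n).
\]
The integral is at least $n\int\psi\,d\nu-n\eta$. Combine this with (\ref{fano}), and let $n\to\infty$ and then $\eta\to0$. Taking the supremum over $\alpha$ gives (\ref{pressure}).

The choice $\psi=0$ shows that $h_\nu(f)\le\log d$. Suppose equality holds. If $f$ were inseparable, its fibres would have at most $d/2$ points, and a small positive constant $\psi$ would contradict (\ref{pressure}). So $f$ is separable.

For $\varphi\in C(X^\an)$ and small real $t$, the function
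\[
\psi=t\varphi-\big(\log P(e^{t\varphi})\big)\circ f
\]
satisfies $P(e^\psi)=1$, and hence (\ref{weight}). By (\ref{pressure}) and the invariance of $\nu$,
\[
t\int\varphi\,d\nu\le\int\log P(e^{t\varphi})\,d\nu=t\int P\varphi\,d\nu+O(t^2).
\]
Since $t$ can have either sign, $f^*\nu=d\nu$. Theorem \ref{equi} now gives $\nu=\mu$. Finally, Theorem \ref{entropy} shows that $h_\mu(f)=\log d$ exactly when $m_f=1$ almost everywhere.
\end{proof}

\begin{remark}
If $m_f>1$ on a set of positive $\mu$-measure, Theorem \ref{unique} says that no invariant measure has entropy $\log d$. It does not identify the measures of maximal entropy in that case, and these can differ from $\mu$ even on the line \cite{FR1}. We have not treated the distribution of periodic points, or maps for which an intermediate dynamical degree is the largest.
\end{remark}

\end{document}
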